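\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\def\F{\mathbb F_2}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cK{\mathcal K}
\def\crH{\mathscr H}
\def\ov{\overline}
\def\Sq{\mathrm{Sq}}
\def\lk{\mathrm{lk}\,}

\title[Stiefel--Whitney classes and homeomorphisms]{Stiefel--Whitney classes of algebraic varieties and homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14P25, 55N33, 57R20, 57R67}
\keywords{Stiefel--Whitney homology class; real algebraic set; Wu formula; blown-up intersection cohomology}

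\begin{document}

\begin{abstract}
The Stiefel--Whitney homology classes of a singular variety are defined from a triangulation. C.~McCrory has asked for a proof that they are topological invariants of real algebraic varieties. We show that the answer depends on the ground field.

With blown-up intersection cochains, we prove a Wu formula for mod~2 Witt spaces. It implies that homeomorphisms of compact complex varieties preserve these classes, that is, the Chern--Schwartz--MacPherson classes modulo~2. Over the reals the statement is false: for each $k\geq2$ there are two homeomorphic compact real algebraic sets such that the $k$-th class vanishes on the first and not on the second.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

D.~Sullivan showed in \cite{Su} that every point of a real analytic space has a link of even Euler characteristic. In a compact polyhedron $X$ with this property, the sum of the $k$-simplices of the barycentric subdivision is a cycle modulo~2. Its class $w_k(X)$ is the $k$-th Stiefel--Whitney homology class. For a smooth manifold it is dual to a tangential Stiefel--Whitney class (\cite{HT1}), and Wu's formula makes it a homotopy invariant.

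For singular spaces, these classes are invariant under PL homeomorphisms (\cite{Ak}) and subanalytic homeomorphisms (\cite{FMc}), but not under homotopy equivalences (\cite{MS}). They are topological invariants of polyhedral mod~2 homology manifolds, see \cite{Ve}. Their topological invariance for real algebraic varieties is a problem proposed by C.~McCrory in the list \cite{Pb}.

There is a second approach to characteristic classes modulo~2. M.~Goresky (\cite{Go}) defined Steenrod squares in intersection cohomology, and from them Wu and Whitney classes of Witt spaces; see also \cite{GP}. D.~Chataur, M.~Saralegi-Aranguren and D.~Tanr\'e realize these operations on cochains (\cite{CST2}). The idea of their work \cite{CST} is to place the cochains on a blow-up of the space. There the products are local, and the cap product gives Poincar\'e duality over any commutative ring.

In this work, we use that idea to compare the two approaches, and we answer McCrory's question.

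\begin{maintheorem}
\leavevmode
\begin{enumerate}[\rm (a)]
\item Let $X$ be a compact complex algebraic variety. Any homeomorphism $h$ from $X$ to a polyhedron $Y$ satisfies $h_*w_k(X)=w_k(Y)$ for all $k$. In particular, the Chern--Schwartz--MacPherson classes modulo~2 are topological invariants.
\item For each $k\geq2$, there are homeomorphic compact real algebraic sets $V_1$, $V_2$ with $w_k(V_1)=0$ and $w_k(V_2)\neq0$.
\end{enumerate}
\end{maintheorem}

The class $w_0$ is given by the Euler characteristics of the components and is invariant. We do not decide the case $k=1$ over the reals.

Part (a) comes from a Wu formula (Theorem~\ref{thm:wu}). It identifies Goresky's Whitney classes with Sullivan's classes of the local intersection Euler characteristic. For (b), we use spaces that are not Witt spaces and whose blow-up is a manifold with boundary. We do surgery on the blow-up, where duality holds over the integral group ring, and we read the change of $w_2$ in a semicharacteristic, in the sense of R.~Lee \cite{Le} and J.~Davis \cite{Da}. The production of non-PL homeomorphisms from algebraic $K$-theory goes back to Milnor \cite{Mi1} and, for the lower $K$-groups, to Anderson and Hsiang \cite{AH}. The algebraic structures come from a realization theorem of Akbulut and King \cite{AK2}, applied to a stratification finer than the topological one.

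\medskip
Section~\ref{sec:back} collects the background. The Wu formula and part (a) are proved in Section~\ref{sec:wu}. In Section~\ref{sec:alg}, we construct a surgery obstruction that is killed by the product with a torus. Section~\ref{sec:books} turns it into a homeomorphism, and Section~\ref{sec:real} gives the algebraic models and the proof of (b).

\medskip
Homology and cohomology have coefficients in $\F$ unless otherwise stated. We write $I=[0,1]$, $cX$ for the closed cone on $X$, and $T^j=\R^j/\Z^j$.

\section{Background}\label{sec:back}

\subsection{Stiefel--Whitney homology classes}

We refer to \cite{FM}, \cite{FMc} for details. Let $X$ be a compact polyhedron. A function $\varphi\colon X\to\F$ is \emph{constructible} if it is constant on the open simplices of some triangulation. We denote by $\lk\varphi(x)$ its Euler integral modulo~2 over the link of $x$. In the barycentric subdivision, set
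$$s_k(\varphi)=\sum_{\sigma_0<\dots<\sigma_k}\varphi(\sigma_k)\,[\sigma_0,\dots,\sigma_k].$$
These chains satisfy
\begin{equation}\label{eq:bord}
\partial s_k(\varphi)=s_{k-1}(\lk\varphi).
\end{equation}
If $\lk\varphi=0$, then $\varphi$ is an \emph{Euler function}, and we set $w_k(\varphi)=[s_k(\varphi)]$ and $w=\sum_kw_k$. The space $X$ is an \emph{Euler space} if $1_X$ is an Euler function, and then $w(X)=w(1_X)$. For a subpolyhedron $A$ and $x\in A$, we have
\begin{equation}\label{eq:local}
\lk 1_A(x)=1+\chi(A,A\setminus x)\pmod 2,
\end{equation}
which depends only on the topology of $A$. We use the product formula $w(X\times Y)=w(X)\times w(Y)$ of \cite{HT2}.

Algebraic sets are given their semialgebraic triangulations (\cite{SY}). For a complex variety, $w_{2k}$ is the reduction of the Chern--Schwartz--MacPherson class and the odd classes vanish. Indeed, both theories commute with direct images and they agree on smooth varieties.

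We give $S^2$ the cell structure with two vertices, two edges and two faces.

\begin{lemma}\label{lem:slice}
Let $X$ be a compact Euler space and $f\colon X\to S^2$ a continuous map such that the preimages of the closed cells are subpolyhedra. Suppose that $X'=f^{-1}(S^1)$ has a topological bicollar in $X$ whose two sides lie over the two open faces. Suppose also that $f^{-1}(S^0)$ has one in $X'$ whose two sides lie over the two open edges. Then, for a vertex $u$,
$$f_*w_2(X)=\chi(f^{-1}(u))\,[S^2].$$
\end{lemma}

\begin{proof}
Let $A$ be the preimage of a closed face. By \eqref{eq:local} and the bicollar, $X'$ is an Euler space and $\lk1_A=1_{X'}$. The chain $s_2(1_X)+s_2(1_A)$ lies over the other closed face. So, by \eqref{eq:bord}, the Mayer--Vietoris boundary of $w_2(X)$ is $w_1(X')$. In the same way, the boundary of $w_1(X')$ is $w_0(f^{-1}(S^0))$. These boundary maps commute with $f_*$, and in $S^2$ their composite sends $[S^2]$ to the sum of the two vertices.
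\end{proof}

\subsection{Blown-up cohomology}

In this paragraph and in Section~\ref{sec:wu}, pseudomanifolds are PL and have no stratum of codimension one. The blow-up of a filtered simplex $\Delta_0*\dots*\Delta_n$ is the prism $c\Delta_0\times\dots\times c\Delta_{n-1}\times\Delta_n$. Compatible cochains on these prisms, with perverse degree bounded by a perversity $\ov p$, form a complex whose cohomology is denoted $\crH^*_{\ov p}(Z)$. Let $\ov t$ and $\ov m$ be the top and lower middle perversities; note that $2\ov m\leq\ov t$. We use the following properties.

\begin{enumerate}[(B1)]
\item There are products $\cup_j$ on cochains, with $\cup_0=\cup$. They add perversities, commute with restrictions and satisfy
$$\delta(a\cup_jb)=a\cup_{j-1}b+b\cup_{j-1}a+\delta a\cup_jb+a\cup_j\delta b.$$
They define $\Sq^i\colon\crH^k_{\ov m}\to\crH^{k+i}_{\ov t}$ by $\Sq^ix=x\cup_{k-i}x$ (\cite{CST2}).
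\item There is a cap product with intersection chains that satisfies the Leibniz rule. For $Z$ closed of dimension $n$, it gives isomorphisms $\crH^k_{\ov p}(Z)\cong H^{\ov p}_{n-k}(Z)$. Let $\int_Zx$ be the augmentation of $x\cap[Z]$ for $x\in\crH^n_{\ov t}(Z)$, and $0$ in the other degrees. Then $\int_Zx\cup x'$ is a perfect pairing between $\crH^k_{\ov p}(Z)$ and $\crH^{n-k}_{\ov t-\ov p}(Z)$ (\cite[Section 4]{CST}).
\item There is a Mayer--Vietoris sequence, coming from a short exact sequence of cochain complexes, and $\crH^*_{\ov p}(Z\times\R)\cong\crH^*_{\ov p}(Z)$ (\cite[Theorems C and D]{CST5}).
\item The groups $\crH^*_{\ov p}$ are the hypercohomology of Deligne's sheaves, so they are modules over $H^*(Z)$. This module structure, the maps between perversities, the cup product and the squares are topological invariants (\cite{GM}, \cite{Go}, \cite{CST2}).
\end{enumerate}
The functional $\int_Z$ is also a topological invariant. Indeed, $\crH^n_{\ov t}(Z)$ is spanned by the generators of $H^n_c$ of small balls in the regular part, and $\int_Z$ takes the value $1$ on them.

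A pseudomanifold is a \emph{Witt space} if Deligne's sheaves of the two middle perversities are isomorphic through the canonical map. This condition is topological. It means that links of even dimension have no middle intersection homology (\cite[Chapter 9]{Fr1}). Unoriented bordism of Witt spaces is a homology theory $\mathfrak N^W_*$. Its coefficients are $\F$ in even degrees, generated by the $\R P^{2j}$, and $0$ in odd degrees (\cite{Go}, \cite{Fr2}).

\begin{lemma}\label{lem:onto}
For a compact polyhedron $X$, the map $\mathfrak N_*(X)\to\mathfrak N^W_*(X)$ from smooth bordism is onto.
\end{lemma}

\begin{proof}
It is onto on the coefficients, which are $\F$-vector spaces, hence on the $E^2$-terms of the Atiyah--Hirzebruch spectral sequences. The first spectral sequence collapses. So does the second one, and the map is onto on $E^\infty$.
\end{proof}

\section{Wu formula and complex varieties. Theorems \ref{thm:wu} and \ref{thm:complex}}\label{sec:wu}

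\subsection{The Wu formula}

Let $Z$ be a closed Witt space. By (B2), the cup product is a perfect pairing on $\crH^*_{\ov m}(Z)$. Following Goresky, we define $v(Z)\in\crH^*_{\ov m}(Z)$ by
$$\int_Zv(Z)\cup x=\int_Z\Sq\,x\quad\text{for all }x\in\crH^*_{\ov m}(Z).$$
For a Witt space $N$, possibly with boundary, let $\iota_N(x)\in\F$ be the Euler characteristic of $H^{\ov m}_*$ of a conical neighborhood of $x$.

\begin{theorem}\label{thm:wu}
For any closed Witt space $Z$, the function $\iota_Z$ is an Euler function and
\begin{equation}\label{eq:wu}
\langle u,w(\iota_Z)\rangle=\int_Zu\cdot\Sq\,v(Z)\quad\text{for all }u\in H^*(Z).
\end{equation}
In particular, $w(\iota_Z)$ is preserved by homeomorphisms.
\end{theorem}

We first show that both sides are invariant under bordism.

\begin{lemma}\label{lem:iota}
If $N$ is a compact Witt space with boundary $Z$, then $\lk\iota_N$ is the extension of $\iota_Z$ by zero.
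\end{lemma}

\begin{proof}
The value $\lk\iota_N(x)$ is the intersection Euler characteristic of the link of $x$. At an interior point, this link is a closed Witt space. It has no middle intersection homology, or it consists of two points, so the value is even by duality. At a boundary point, the link is the cone on the link in $Z$, and the value is $\iota_Z(x)$.
\end{proof}

\begin{lemma}\label{lem:double}
Let $N$ be a compact Witt space with boundary $Z$. If $u\in H^*(Z)$ extends to $N$, then $\int_Zu\cdot\Sq\,v(Z)=0$.
\end{lemma}

\begin{proof}
Cover the double $D$ of $N$ by open neighborhoods $U_1$, $U_2$ of its two halves, with $U_1\cap U_2=Z\times\R$. Let $\beta\colon\crH^*_{\ov p}(Z)\to\crH^{*+1}_{\ov p}(D)$ be the connecting map. If $x$ is a cocycle on $U_1\cap U_2$, we write $x=a_1+a_2$ with $a_i$ defined on $U_i$. Then $\beta x$ is represented by $\delta a_i$ on $U_i$.

$\bullet$ \emph{We have $\int_D\beta x=\int_Zx$.} Write the fundamental cycle of $D$ as $\gamma_1+\gamma_2$, with $\gamma_i$ in $U_i$ and $\partial\gamma_i=\gamma$ the fundamental cycle of $Z$. By the Leibniz rule, $\delta a_i\cap\gamma_i$ and $a_i\cap\gamma$ have the same augmentation. We add over $i$.

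$\bullet$ \emph{The map $\beta$ commutes with $\Sq$.} Set $b_i=a_i\cup_ja_i+a_i\cup_{j+1}\delta a_i$. From (B1) we get $\delta b_i=\delta a_i\cup_{j+1}\delta a_i$ and, on $U_1\cap U_2$,
$$b_1+b_2=x\cup_jx+\delta(x\cup_{j+1}a_1).$$

$\bullet$ \emph{The class $v(D)$ restricts to $v(Z)$.} For $x\in\crH^*_{\ov m}(Z)$, the two previous points give
$$\int_Zv(D)|_Z\cup x=\int_Dv(D)\cup\beta x=\int_D\Sq\,\beta x=\int_Z\Sq\,x.$$

The class $u$ extends to $D$ by the folding map. So $u\cdot\Sq\,v(Z)$ is the restriction of a class on $D$. It is killed by $\beta$, and its integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wu}]
Lemma~\ref{lem:iota}, with empty boundary, shows that $\iota_Z$ is an Euler function. Fix $u\in H^*(Z)$. To a map $f\colon Z'\to Z$ from a closed Witt space, we associate the two numbers
$$\langle f^*u,w(\iota_{Z'})\rangle\quad\text{and}\quad\int_{Z'}f^*u\cdot\Sq\,v(Z').$$
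Both define homomorphisms on $\mathfrak N^W_*(Z)$, the first by \eqref{eq:bord} and Lemma~\ref{lem:iota}, the second by Lemma~\ref{lem:double}. They agree on smooth manifolds, by \cite{HT1} and the classical Wu formula. By Lemma~\ref{lem:onto}, they agree on the identity of $Z$. The last assertion follows from (B4).
\end{proof}

\subsection{Complex varieties}

\begin{theorem}\label{thm:complex}
Let $X$ be a compact complex algebraic variety and $h\colon X\to Y$ a homeomorphism onto a polyhedron. Then $h_*w(X)=w(Y)$.
\end{theorem}

\begin{proof}
Call a function on $X$ \emph{intrinsic} if its value at $x$ depends only on the homeomorphism type of the germ $(X,x)$. An intrinsic function is constant on the open simplices of every triangulation of $X$ or of $Y$. Let $\varphi\colon X\to\F$ be intrinsic and constructible in the sense of complex algebraic geometry. We prove that $\varphi$ and $\varphi\circ h^{-1}$ are Euler functions with $h_*w(\varphi)=w(\varphi\circ h^{-1})$. The theorem is the case $\varphi=1$.

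We argue by induction on the complex dimension $d$ of the closure $A$ of $\{\varphi=1\}$. Let $Z$ be the union of the $d$-dimensional components of $A$. It is the set of points where $A$ has topological dimension $2d$. So $1_Z$ is intrinsic and $Z'=h(Z)$ is a subpolyhedron.

The variety $Z$ is a Witt space, since it has a stratification with even codimensions. The polyhedron $Z'$ has pure dimension $2d$ and is a topological manifold outside a subset of codimension two. Hence it is a pseudomanifold, and it is a Witt space. Theorem~\ref{thm:wu} gives $h_*w(\iota_Z)=w(\iota_{Z'})$, and $\iota_{Z'}=\iota_Z\circ h^{-1}$.

The function $\iota_Z$, extended by zero, is intrinsic and algebraically constructible. It equals $1$ at the smooth points of $Z$. So the support of $\varphi+\iota_Z$ has dimension less than $d$, and the induction hypothesis applies to it.
\end{proof}

\section{A surgery obstruction killed by a torus}\label{sec:alg}

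\subsection{Recollections}

We denote by $L^s_n$, $L^h_n$, $L^p_n$ the quadratic surgery groups of based, free and projective modules. Let $C_2=\{1,\tau\}$. A group $\Gamma\times C_2$ always carries the orientation character $\omega$ that is trivial on $\Gamma$ and sends $\tau$ to $-1$. Besides the obstruction and realization theorems of \cite{Wa}, we use the following facts.

\begin{enumerate}[(S1)]
\item The product with the circle induces homomorphisms $L^p_n(A)\to L^h_{n+1}(A[z^{\pm1}])$ and, for group rings, $L^h_n(A)\to L^s_{n+1}(A[z^{\pm1}])$. They are natural in the ring with involution $A$ and compatible with the changes of decoration (\cite{Sh}, \cite{Ra}).
\item The group $L_n(\Z[C_2],\omega)$ is $\Z/2$ for $n$ even and $0$ for $n$ odd (\cite[Theorem 13A.1]{Wa}).
\item The Whitehead groups of $C_2\times\Z^j$ vanish (\cite{BM}). So, by \cite{Sh}, each element of $L^s_n(\Z[\Z^3\times C_2],\omega)$ is a sum $\sum_Jz_J\times T^J$ over the coordinate subtori of $T^3$, with $z_J\in L_{n-|J|}(\Z[C_2],\omega)$.
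\end{enumerate}

\subsection{Reduction modulo 2}

Set $\Lambda=\Z[\Gamma]$, $R=\F[\Gamma]$ and $A=\Z[\Gamma\times C_2]$. Sending $\tau$ to $(1,-1)$ gives
$$A=\{(x,x')\in\Lambda\times\Lambda\mid x\equiv x'\bmod 2\},\qquad\ov{(x,x')}=(\ov{x'},\ov x).$$
Let $\varepsilon=\pm1$. An $\varepsilon$-quadratic form $(\lambda,\mu)$ over $A$ has its function $\mu$ valued in $Q(A)=A/\{a-\varepsilon\ov a\}$.

\begin{lemma}\label{lem:Q}
An element of $Q(A)$ is determined by its symmetrization $a+\varepsilon\ov a\in A$ and its image in $Q(R)$.
\end{lemma}

\begin{proof}
The kernel of the symmetrization is the $\F$-vector space with basis the $g\in\Gamma\times C_2$ such that $g^2=1$ and $\omega(g)=-\varepsilon$. These elements have distinct images in $\Gamma$, of order at most two. Such images are linearly independent in $Q(R)$.
\end{proof}

\begin{lemma}\label{lem:patch}
If an element of $L^h_{2k}(A)$ vanishes in $L^h_{2k}(R)$, then it vanishes in $L^p_{2k}(A)$.
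\end{lemma}

\begin{proof}
Let $\varepsilon=(-1)^k$. We represent the element by a form $(\lambda,\mu)$ on $A^r$ whose reduction is hyperbolic. This reduction has a Lagrangian $F_0$ which is the image of a coordinate subspace by some $\gamma\in GL_r(R)$. Add the hyperbolic form on $A^r\oplus A^r$ and replace $F_0$ by $F_0\oplus R^r\oplus0$. Then $\gamma$ can be replaced by $\gamma\oplus\gamma^{-1}\oplus1$, which is a product of elementary matrices and lifts to $\Lambda$. So we may suppose that $F_0$ is the reduction of a direct summand $F$ of $\Lambda^r$.

The matrix of $\lambda$ is a pair $(l,\varepsilon l^*)$ with $l\in GL_r(\Lambda)$. The module
$$F'=\{u'\in\Lambda^r\mid u'^*lu=0\text{ for all }u\in F\}$$
is a direct summand, with reduction $F_0^\perp=F_0$. By Milnor patching (\cite[\S2]{Mi2}), $N=A^r\cap(F\times F')$ is a direct summand of $A^r$ that projects onto $F$ and onto $F'$. Since
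$$\lambda((u,u'),(v,v'))=(u'^*lv,\;\varepsilon u^*l^*v'),$$
we have $N=N^\perp$. By Lemma~\ref{lem:Q}, $\mu$ vanishes on $N$. So $N$ is a projective Lagrangian.
\end{proof}

\subsection{The element $y$}

Let $G=S_3\times C_2$. It acts on $\Omega=\{1,2,3,4\}$ through the standard action of $S_3$, with $4$ fixed. We now take $\Gamma=S_3$ and $\varepsilon=-1$.

\begin{proposition}\label{prop:y}
There is an automorphism $\alpha$ of the hyperbolic $(-1)$-quadratic form on $A\oplus A$ with the following properties, where $F_1=0\oplus A$ and $F_2=\alpha(A\oplus0)$.
\begin{enumerate}[\rm (i)]
\item The space $\big(A^2/(F_1+F_2)\big)\otimes_A\F[\Omega]$ has dimension one.
\item The class $y\in L^h_7(A)$ of the formation $(A^2;F_1,F_2)$ satisfies $y\times T^3=0$ in $L^s_{10}(\Z[\Z^3\times G],\omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
$\bullet$ \emph{Construction.} Let $e\in R$ be the sum of the two $3$-cycles. It is a central idempotent and $eR=\mathrm{End}(V)$, where $V$ is the simple module of dimension two. The elements $\theta=e(1+(12))$ and $\theta'=e(1+(23))$ are self-conjugate. In a suitable basis of $V$, they are the two off-diagonal matrix units. So $p=\theta'\theta$ and $\ov p=\theta\theta'$ are the diagonal ones. Set
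$$\alpha_0=\begin{pmatrix}1&\theta'\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\theta&1\end{pmatrix}\begin{pmatrix}1&\theta'\\0&1\end{pmatrix}=\begin{pmatrix}1+p&\theta'\\\theta&1+\ov p\end{pmatrix}.$$
We have $(1+\ov p)\theta=0$, $\theta'(1+\ov p)=0$ and $(1+\ov p)^2+\theta\theta'=1$. So the columns of $\alpha_0$ form a hyperbolic pair for $\mu(x,x')=\ov xx'$, and $\alpha_0$ is an automorphism of the hyperbolic quadratic form over $R$.

Being a product of elementary matrices, $\alpha_0$ lifts to some $g\in GL_2(\Lambda)$. Let $J$ be the matrix of the hyperbolic $(-1)$-hermitian form, and define $g'$ by $g^*Jg'=J$. Then $g'$ also reduces to $\alpha_0$. So $\alpha=(g,g')$ belongs to $GL_2(A)$ and preserves $\lambda$. By Lemma~\ref{lem:Q}, it preserves $\mu$.

$\bullet$ \emph{Proof of (i).} The space in question is $\F[\Omega]/(1+p)\F[\Omega]\cong p\,\F[\Omega]$. Now $\F[\Omega]=\F\oplus\F\oplus V$, and $p$ is zero on $\F$ and has rank one on $V$.

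$\bullet$ \emph{Proof of (ii).} The hyperbolic form over $R$ is the orthogonal sum of $pR\oplus\ov pR$ and $(1+p)R\oplus(1+\ov p)R$. The reductions of $F_1$ and $F_2$ split accordingly. They are equal in the first summand and complementary in the second. So $y$ vanishes in $L^p_7(R)$.

By (S1), $y\times S^1$ vanishes in $L^h_8(R[z^{\pm1}])$. Lemma~\ref{lem:patch}, for the group $\Z\times S_3$, shows that it vanishes in $L^p_8(A[z^{\pm1}])$. Using (S1) twice more, we get $y\times T^2=0$ in $L^h_9$ and $y\times T^3=0$ in $L^s_{10}$.
\end{proof}

\section{Surgery on the blow-up}\label{sec:books}

\subsection{Books}

With $a=((12),1)$ and $b=((23),\tau)$, we have
\begin{equation}\label{eq:pres}
G=\langle a,b\mid a^2,\;b^2,\;(ab)^6\rangle.
\end{equation}
Let $\cK$ be the $2$-complex of this presentation. For a space $B$ with a map to $\cK$, we denote by $\hat B\to B$ the covering with fiber $\Omega$.

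\begin{definition}
A \emph{book} $L=(B,M)$ of dimension $n$ consists of a smooth $(n-1)$-manifold $B$ with a map to $\cK$, and a smooth $n$-manifold with corners $M$ having $\hat B$ as a face. We also write $L$ for the space obtained from $M$ by collapsing $\hat B$ onto $B$. We call $B$ the \emph{binding} and $M$ the \emph{blow-up}. The boundary of $L$ is the book formed by $\partial B$ and the other faces of $M$.
\end{definition}

Near $B$, the space $L$ is a bundle with fiber $c\Omega$. An isomorphism of books is a pair of diffeomorphisms compatible with the coverings and the collars. A map from $L$ to a manifold is \emph{smooth} if it is smooth on $B$ and $M$ and constant on the fibers $c\Omega$ near $B$. Its generic fibers are books. For a compact book, we have $\chi(L)=\chi(M)-3\chi(B)$, and \eqref{eq:bord} gives
\begin{equation}\label{eq:even}
\chi(\partial L)\equiv0\pmod2.
\end{equation}

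\begin{proposition}\label{prop:torus}
There are closed books $L$ and $L'$ of dimension $7$, each the boundary of a compact book, and a cobordism of books $Y_1$ from $L\times T^3$ to $L'\times T^3$, such that:
\begin{enumerate}[\rm (i)]
\item $Y_1$ is isomorphic to $L\times T^3\times I$, relative to $L\times T^3$;
\item the projections of the two ends extend to a smooth map $Y_1\to T^3$ whose generic fiber has odd Euler characteristic.
\end{enumerate}
\end{proposition}

\begin{proof}
$\bullet$ \emph{The book $L$.} Let $B_0$ be a $7$-dimensional handlebody with one handle for each cell of $\cK$ and with orientation character $\omega$. Its boundary $B$ has fundamental group $G$. The manifold $\hat B_0$ is not orientable. By interior surgeries on $0$-spheres and on orientation-preserving circles, we change it into a connected manifold $M$ whose orientation character is an isomorphism $\pi_1M\cong C_2$. Then $L=(B,M)$ is the boundary of the book formed by $B_0$ and the trace of these surgeries.

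$\bullet$ \emph{A cobordism $Y$.} We realize the formation of Proposition~\ref{prop:y} on $B$ (\cite[Theorem 6.5 and \S17D]{Wa}). We get a normal map $U\to B\times I$ with obstruction $y$, which is the identity on one end $B$ and a homotopy equivalence on the other end $B'$. The manifold $U$ is obtained from $B\times I$ by attaching a $3$-handle and a $4$-handle. Its kernels over $A$ vanish below degree $3$, and $K_3(U)=A^2/(F_1+F_2)$. So Proposition~\ref{prop:y}(i) gives, with coefficients in $\F$,
\begin{equation}\label{eq:semi}
\sum_{i\leq3}\dim K_i(\hat U)=1.
\end{equation}

The normal map $M\cup\hat U\to M\cup(\hat B\times I)\cong M$ is a homotopy equivalence on the boundary. Its obstruction lies in $L_7(\Z[C_2],\omega)=0$. So it is normally cobordant, relative to the boundary, to a homotopy equivalence $M'\to M$. The cobordism is a normal map $P\to M\times I$, where $P$ has the faces $M$, $\hat U$ and $M'$. Thus $Y=(U,P)$ is a cobordism from $L$ to $L'=(B',M')$, and $L'$ is a boundary.

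$\bullet$ \emph{For any such $P$, the number $\chi(Y)$ is odd.} Since $U$ has odd dimension, $\chi(U)=\chi(B)$. Hence
$$\chi(Y)-\chi(L)=\chi(P)-\chi(M)=\sum_i(-1)^i\dim K_i(P).$$
Consider the exact sequence of kernels
$$K_4(P)\xrightarrow{j}K_4(P,\partial P)\to K_3(\partial P)\to K_3(P)\to\dots\to K_0(P,\partial P)\to0.$$
Duality on $P$ gives $\dim K_i(P,\partial P)=\dim K_{8-i}(P)$. Therefore
$$\sum_i\dim K_i(P)\equiv\operatorname{rank}j+\sum_{i\leq3}\dim K_i(\partial P)\pmod2.$$
The map $j$ is the intersection form on the kernel. The Wu class $v_4(P)$ is pulled back from $M\times I$, because the map is normal, so it is orthogonal to the kernel. Thus the form is alternating and its rank is even. The faces $M$ and $M'$ have no kernel, so $K_i(\partial P)=K_i(\hat U)$. We conclude with \eqref{eq:semi}, since $\chi(L)$ is even by \eqref{eq:even}.

$\bullet$ \emph{The product with $T^3$.} By Proposition~\ref{prop:y}(ii), there is a normal cobordism $\Theta$, relative to the boundary, from $U\times T^3$ to a simple homotopy equivalence $U_1\to B\times I\times T^3$. Then
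\begin{equation}\label{eq:residual}
(P\times T^3)\cup\hat\Theta\longrightarrow M\times I\times T^3
\end{equation}
is a normal map and a homotopy equivalence on the boundary. By (S3), its obstruction is a sum $\sum_Jz_J\times T^J$.

We pull everything back along the covering $x\mapsto2x$ of $T^3$. The products with $T^3$ are unchanged, and $z_J$ is multiplied by $2^{3-|J|}$. By (S2), the obstruction becomes $z\times T^3$ with $z\in L_8(\Z[C_2],\omega)$. We glue to $P$, along $M'$, a normal cobordism relative to $\partial M'$ that realizes $-z$. This changes $M'$, $L'$ and $Y$, but $\chi(Y)$ remains odd by the previous step.

Now \eqref{eq:residual} has no obstruction. Let $\Xi$ be a normal cobordism, relative to the boundary, from it to a simple homotopy equivalence $P_1\to M\times I\times T^3$. We set $Y_1=(U_1,P_1)$.

$\bullet$ \emph{Proof of (i) and (ii).} The $s$-cobordism theorem gives a product structure on $U_1$. We lift it to $\hat U_1$, and the relative $s$-cobordism theorem extends it to $P_1$. This proves (i).

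The book $(\Theta,\Xi)$ is a cobordism from $Y\times T^3$ to $Y_1$, relative to the ends. The normal maps give a map from it to $T^3$, which is the projection on $Y\times T^3$ and which we make smooth. The boundary of a generic fiber is the union, along $L\sqcup L'$, of $Y$ and a generic fiber of $Y_1$. So (ii) follows from \eqref{eq:even}.
\end{proof}

\subsection{The homeomorphism}

\begin{proposition}\label{prop:homeo}
There is a compact cobordism of books $W$ from $L\times S^2$ to $L'\times S^2$ such that:
\begin{enumerate}[\rm (i)]
\item the space $X=(cL\times S^2)\cup W\cup(cL'\times S^2)$ is homeomorphic to $(S^0*L)\times S^2$;
\item the projections of the two ends extend to a smooth map $f\colon W\to S^2$ whose generic fiber has odd Euler characteristic.
\end{enumerate}
\end{proposition}

\begin{proof}
We lift the map of Proposition~\ref{prop:torus}(ii) to $\Phi\colon L\times\R^3\times I\to\R^3$. For $z\in L\times\R^3$, write $x(z)=\Phi(z,0)$ and $x'(z)=\Phi(z,1)$. So $x$ is the projection. The top end is identified with $L'\times\R^3$, and $x'$ is the projection of that product. By periodicity, there is a constant $C$ such that
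\begin{equation}\label{eq:bounded}
|\Phi(z,t)-x(z)|\leq C\quad\text{for all }(z,t).
\end{equation}
After a translation, $0$ is a regular value of $\Phi$, and $\chi(\Phi^{-1}(0))$ is odd. Choose $r>C$ and $r'>r+C$, and set
$$W=\{z\in L\times\R^3\mid|x(z)|\geq r,\;|x'(z)|\leq r'\}.$$
This is a compact book with boundary $(L\times S^2)\sqcup(L'\times S^2)$. Let $\rho\colon W\to I$ be a smooth function, regular along the boundary, such that $\rho^{-1}(0)$ and $\rho^{-1}(1)$ are the two ends. We identify $W$ with the graph of $\rho$. The map of its binding to $\cK$ then factors, on the two ends, through the projections to $B$ and $B'$.

$\bullet$ \emph{Proof of (i).} Let $E=(cL\times S^2)\cup\{z\mid|x(z)|\geq r\}$. The space $(S^0*L)\times S^2$ is the compactification of $E$ by a sphere in which $z$ tends to $u\in S^2$ when $|x(z)|\to\infty$ and $x(z)/|x(z)|\to u$. Since
$$E=(cL\times S^2)\cup W\cup\big(L'\times\{|x'|\geq r'\}\big),$$
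the space $X$ is the compactification of $E$ defined in the same way by $x'$. By \eqref{eq:bounded}, the two compactifications coincide.

$\bullet$ \emph{Proof of (ii).} By \eqref{eq:bounded}, $\Phi$ does not vanish on the graph of $\rho$. We set $f=\Phi/|\Phi|$; it is the projection on each end. Extend $\rho$ by $0$ where $|x|\leq r$, and consider the compact book
$$Q=\{(z,t)\mid|x'(z)|\leq r',\;t\geq\rho(z)\}.$$
It contains $\Phi^{-1}(0)$. For a generic $u\in S^2$, the preimage in $Q$ of the closed ray through $u$ is a book. Its boundary is the union of $\Phi^{-1}(0)$, $L\times[0,r]$, $f^{-1}(u)$ and $L'\times[0,r']$, glued along two copies of $L$ and two copies of $L'$. By \eqref{eq:even}, we get $\chi(f^{-1}(u))\equiv\chi(\Phi^{-1}(0))\pmod 2$.
\end{proof}

\section{Real algebraic sets. Theorem \ref{thm:real}}\label{sec:real}

\begin{theorem}\label{thm:real}
There are homeomorphic compact real algebraic sets $V_1$, $V_2$ of dimension $10$ with $w_2(V_1)=0$ and $w_2(V_2)\neq0$. For each $k\geq2$, the class $w_k$ vanishes on $V_1\times T^{k-2}$ and does not vanish on $V_2\times T^{k-2}$.
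\end{theorem}

We postpone the proof to the end of the section.

\subsection{$A$-spaces}

We recall the notion introduced by Akbulut and King.

\begin{definition}
An \emph{$A_0$-space} is a compact smooth manifold, possibly with boundary. An \emph{$A_j$-space} is obtained from an $A_{j-1}$-space $X_0$ by attaching finitely many products $S_i\times c\Sigma_i$ along disjoint pieces $S_i\times\Sigma_i$ of $\partial X_0$. Here $S_i$ is a compact smooth manifold, $\Sigma_i$ is the boundary of an $A_{j-1}$-space, and the attaching maps respect the strata and the trivializations already constructed. An \emph{$A$-space} is an $A_j$-space for some $j$.
\end{definition}

Thus the strata of an $A$-space have compatible product neighborhoods, and their links bound. The realization theorem is the following (\cite{AK1}, \cite{AK2}).

\begin{quote}
\emph{A closed $A$-space is homeomorphic to a real algebraic set, by a homeomorphism that carries its stratification to the singular stratification of the algebraic set.}
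\end{quote}

In particular, the images of the strata are semialgebraic. The binding of a book has no product neighborhood in general, so we subdivide it.

\begin{lemma}\label{lem:bookA}
A compact book becomes an $A$-space after a subdivision of its binding. A subdivision of this kind on the boundary extends to the whole book.
\end{lemma}

\begin{proof}
We stratify $\cK$ by the dual cells. These are the center of each $2$-cell; for each edge, its midpoint together with the radii that reach it; and the complement. Each of these strata is contractible, and we trivialize the covering over it. After a homotopy, which does not change the book up to isomorphism, the map $B\to\cK$ is transverse to the cells in the sense of \cite[Chapter VII]{BRS}. This can be done relative to the boundary.

The preimages of the dual cells then stratify $B$, with compatible product neighborhoods in the book. The links are $\Omega$, the space $\Sigma_e=\partial(D^1\times c\Omega)$ for a generator $e$, and the space $\Sigma_r=\partial(D^2\times c\Omega)$ for a relator $r$. They carry the strata and trivializations pulled back by the characteristic maps. We must show that they bound. In each case, we attach pieces to one end of $\Sigma\times I$ until that end is empty.

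$\bullet$ The four points of $\Omega$ bound two intervals.

$\bullet$ The link $\Sigma_e$ has two singular points, with neighborhoods identified with $c\Omega$. We attach $I\times c\Omega$ along these identifications. A closed $1$-manifold remains, and it bounds.

$\bullet$ The link $\Sigma_r$ has one point stratum, with link $\Sigma_e$, for each occurrence of $e$ in $r$. In \eqref{eq:pres}, \emph{each generator occurs an even number of times in each relator}. So we can pair these points and attach a copy of $I\times c\Sigma_e$ to each pair. The singular strata that remain are circles with neighborhoods $S^1\times c\Omega$, and we attach copies of $D^2\times c\Omega$ to them. A closed surface remains.

Each of these operations replaces $S^j\times c\Sigma$ by $D^{j+1}\times\Sigma$, with $\chi(\Sigma)$ even. So it preserves the parity of the Euler characteristic. Since $\chi(\Sigma_r)=4$, the surface has even Euler characteristic, and it bounds.
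\end{proof}

An arbitrary homeomorphism does not determine $w_2$ of the algebraic model. To keep control of this class, we include the cells of $S^2$ in the stratification.

\begin{lemma}\label{lem:mark}
Let $X$ be a closed $A$-space and $f\colon X\to S^2$ a map that is constant on the cones $c\Sigma$ near each stratum. Suppose that $f$ is smooth on each stratum and transverse there to the cells of $S^2$. Then the intersections of the strata with the preimages of the cells stratify $X$ as an $A$-space.
\end{lemma}

\begin{proof}
We trivialize the normal bundles of the preimages of the cells, starting with the lowest strata and extending constantly along the cones. A new stratum then has a product neighborhood with fiber $C\times c\Sigma$. Here $\Sigma$ is an old link and $C$ is the stratified normal slice of a cell: a point, an interval with its midpoint, or a disc with a diameter and its center.

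We show that $\partial(C\times c\Sigma)$ bounds when $C$ is not a point. We have $\partial C=\partial Z'$, where $Z'$ is an interval or a disc with a chord, and $\Sigma=\partial Z$. Attach $C\times Z$ along $C\times\Sigma$. What remains is $\partial C\times(c\Sigma\cup Z)$, which bounds $Z'\times(c\Sigma\cup Z)$. The links in $C\times Z$ involve old links of smaller depth. Those in $Z'\times(c\Sigma\cup Z)$ involve no deeper old link and a slice of smaller dimension. So the result follows by induction.
\end{proof}

\subsection{The two varieties}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
We apply Lemma~\ref{lem:bookA} to $L$ and $L'$, and we extend these structures to the compact books that they bound. We also extend the product structures of $L\times S^2$ and $L'\times S^2$ to $W$. Then $S^0*L$ and the space $X$ of Proposition~\ref{prop:homeo} are closed $A$-spaces.

$\bullet$ \emph{The set $V_1$.} Let $V_0$ be a real algebraic set homeomorphic to $S^0*L$, and set $V_1=V_0\times S^2$. We have $w(S^2)=[S^2]$, so $w_2(V_1)=w_0(V_0)\times[S^2]$. This class is zero, because $V_0$ is connected and $\chi(V_0)=2-\chi(L)$ is even.

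$\bullet$ \emph{The set $V_2$.} Extend $f\colon W\to S^2$ to $X$ by the projections. After a homotopy in the interior of $W$, it satisfies the hypotheses of Lemma~\ref{lem:mark}. By \eqref{eq:even}, such a homotopy does not change the parity of the Euler characteristic of the regular fibers. The fiber in $X$ over a vertex $u$ is obtained from the fiber in $W$ by adding $cL$ and $cL'$. So $\chi(f^{-1}(u))$ is odd.

Let $V_2$ be a real algebraic model of $X$ for the structure given by Lemma~\ref{lem:mark}. The preimages in $V_2$ of the closed cells of $S^2$ are unions of strata. They are semialgebraic, hence subpolyhedra of a semialgebraic triangulation. The bicollars required in Lemma~\ref{lem:slice} exist in $X$ by transversality, and they are carried to $V_2$ by the homeomorphism. That lemma gives $f_*w_2(V_2)=[S^2]\neq0$.

By Proposition~\ref{prop:homeo}(i), $V_1$ and $V_2$ are homeomorphic. Finally, $w(T^j)=[T^j]$, so $w_k(V_i\times T^{k-2})=w_2(V_i)\times[T^{k-2}]$.
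\end{proof}

Theorems~\ref{thm:complex} and~\ref{thm:real} together give the Main Theorem.

\begin{remark}
The proof of Theorem~\ref{thm:complex} breaks down for $V_2$ along the binding, where the space is not a Witt space. The homology of the link there is the local system $\F[\Omega]=\F\oplus\F\oplus V$, and the odd number in \eqref{eq:semi} comes entirely from the simple summand $V$.
\end{remark}

\end{document}
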